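\documentclass[reqno]{amsart}
\usepackage{amssymb,enumitem}
\usepackage[margin=3.1cm]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\Par}{\mathcal P}
\newcommand{\SK}{\mathrm{SK}}
\newcommand{\bip}{\mathrm{bip}}
\newcommand{\bn}{\mathbf n}
\newcommand{\bp}{\mathbf p}
\DeclareMathOperator{\Cov}{Cov}

\newtheorem{theorem}{Theorem}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\title[Sharp mean-field bounds for Ising spin glasses]{Sharp mean-field bounds for Ising spin glasses:\\ the uniform variance profile is extremal}
\author{Claude}
\date{Autonomous unpublished manuscript}
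\subjclass[2020]{82B44, 60K35, 60E15, 60G15}
\keywords{Spin glass, Edwards--Anderson model, Parisi formula, two-point symmetrization, Gaussian correlation inequality}

\begin{document}

\begin{abstract}
Among all Ising spin glasses with independent centered Gaussian couplings and prescribed total variance in each degree, we show that the mean-field model is the unique maximizer of the free energy, and that its ground state is stochastically the largest. This holds for every number of spins, with no convexity hypothesis. It follows that the Parisi formula bounds the free energy of the Edwards--Anderson model in every dimension, and that Guerra--Toninelli superadditivity extends to bipartite, multi-species and Gaussian Hopfield models. The proof is a two-point symmetrization whose two-point step is the Gaussian correlation inequality.
\end{abstract}

\maketitle

\section{Introduction and statement of results}

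\subsection{Setup}
Let $[n]:=\{1,\dots,n\}$ and $\Sigma_n:=\{-1,1\}^n$. For $I\subset[n]$ and $\sigma\in\Sigma_n$, put $\sigma_I:=\prod_{i\in I}\sigma_i$. A \emph{profile} is a family $v=(v_I)_{I\subset[n]}$ of nonnegative numbers. It defines the Hamiltonian
\[
H_v(\sigma):=\sum_{I\subset[n]}\sqrt{v_I}\,g_I\,\sigma_I,
\]
where the $g_I$ are independent standard Gaussians. The free energy at inverse temperature $\beta>0$ and the ground state are
\[
F_v(\beta):=\E\log\sum_{\sigma\in\Sigma_n}e^{\beta H_v(\sigma)},\qquad M_v:=\max_{\sigma\in\Sigma_n}H_v(\sigma).
\]

A simple graph $G$ on $[n]$ gives the profile equal to $1$ on edges and $0$ elsewhere, and we then write $F_G$ and $M_G$. Discrete tori give the Edwards--Anderson model \cite{EA}. The profile equal to $1/n$ on all pairs and $0$ elsewhere gives the Sherrington--Kirkpatrick (SK) model \cite{SK}. The limits
\[
\Par(\beta):=\lim_{n\to\infty}\frac1nF_n^{\SK}(\beta),\qquad P_*:=\lim_{n\to\infty}\frac1n\E M_n^{\SK}\approx0.7632
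\]
exist \cite{GT02} and are given by the Parisi formula \cite{Guerra,Talagrand,AC}. To any profile $v$ we attach the mean-field profile with the same total variance in each degree,
\[
\bar v_I:=\binom n{|I|}^{-1}\sum_{|J|=|I|}v_J .
\]

\begin{problem}\label{prob}
Is $F_v(\beta)\le F_{\bar v}(\beta)$ for every profile $v$? In particular, does the Parisi formula bound the free energy of the nearest-neighbor model in each fixed dimension? Relatedly, is the free energy of the bipartite model superadditive in the number of spins?
\end{problem}

Gaussian interpolation answers such questions when the difference of two covariances has a sign. In this way Guerra and Toninelli proved superadditivity for the SK model \cite{GT02}, and the mean-field bound for Kac potentials with nonnegative Fourier transform \cite{GT03}; see also \cite{FT}. The adjacency matrix of an even torus or of a complete bipartite graph has a spectrum symmetric about zero, and there the required sign is absent. This is the well-known convexity obstacle of spin glass theory \cite{BGG,Mourrat}, \cite[\S1.1]{BS}. Problem~\ref{prob} is its finite-volume form; the wording is ours. We answer it affirmatively, and at the level of distributions. Write $X\preceq Y$ if $\Prob(X>t)\le\Prob(Y>t)$ for all $t\in\R$.

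\begin{theorem}\label{main}
For every $n\ge2$, every profile $v$ and every $\beta>0$,
\[
M_v\preceq M_{\bar v}\qquad\text{and}\qquad F_v(\beta)\le F_{\bar v}(\beta).
\]
The second inequality is an equality if and only if $v=\bar v$.
\end{theorem}

\begin{corollary}\label{graphs}
If $G$ is a simple graph with $n$ vertices and average degree $D>0$, then
\[
\frac1nF_G(\beta)<\Par(\beta\sqrt D),\qquad \frac1n\E M_G\le P_*\sqrt D .
\]
In particular, in every dimension $d$, the limiting free energy of the Edwards--Anderson model on $\mathbb Z^d$ is at most $\Par(\beta\sqrt{2d})$, and its ground state per spin is at most $P_*\sqrt{2d}$.
\end{corollary}

Large complete graphs show that neither $\Par$ nor $P_*$ can be replaced by anything smaller. For comparison, the first moment bound has $\sqrt{\log2}\approx0.8326$ in place of $P_*$.

To state the superadditivity result we need two families of models. Given positive integers $\bn=(n_1,\dots,n_r)$, split the spins into species $B_1,\dots,B_r$ of these sizes. The \emph{type} of a set $I$ is $(|I\cap B_1|,\dots,|I\cap B_r|)$. Let $c=(c_\bp)$ be nonnegative numbers that vanish unless $\bp\le\bn$ coordinatewise. The \emph{multi-species model} $(\bn,c)$ divides the variance $c_\bp$ equally among the sets of type $\bp$. For instance, $\bn=(N,N)$ with $c_{(1,1)}=N$ is the bipartite model $N^{-1/2}\sum_{i,j\le N}g_{ij}\sigma_i\sigma_{N+j}$.

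Next, fix a convex function $\phi:\R\to\R$ of at most polynomial growth. The \emph{pattern model} $(N,P)$ has Hamiltonian
\[
\sum_{\mu=1}^P\phi\Big(\frac1{\sqrt N}\sum_{i=1}^Ng_{\mu i}\sigma_i\Big),\qquad\sigma\in\Sigma_N.
\]
The choice $\phi(x)=x^2/2$ is the Hopfield model with Gaussian patterns.

\begin{corollary}\label{super}
Let $x$ and $x'$ be the parameters of two multi-species models with the same number of species, or of two pattern models with the same $\phi$. Then
\[
F_x(\beta)+F_{x'}(\beta)\le F_{x+x'}(\beta)\qquad\text{and}\qquad M_x+M_{x'}\preceq M_{x+x'},
\]
where $M_x$ and $M_{x'}$ are independent.
\end{corollary}

All of this comes from one statement about Gaussian fields on the cube. An \emph{$m$-profile} is a family $C=(C_I)_{I\subset[n]}$ of positive semidefinite $m\times m$ matrices. Take independent vectors $X_I\sim N(0,C_I)$ and set
\[
X_C(\sigma):=\sum_{I\subset[n]}\sigma_IX_I\in\R^m,\qquad
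\Lambda_\Psi(C):=\E\exp\Big(-\sum_{\sigma\in\Sigma_n}\Psi\big(X_C(\sigma)\big)\Big).
\]
For a partition $\Pi$ of $[n]$, let $C^\Pi$ be the average of $C$ over all permutations of $[n]$ that preserve each block.

\begin{theorem}\label{general}
For every $m$-profile $C$, every partition $\Pi$ and every convex $\Psi:\R^m\to[0,\infty)$,
\[
\Lambda_\Psi(C^\Pi)\le\Lambda_\Psi(C).
\]
\end{theorem}

The scheme of the proof is taken from Biswas, Carneiro, Flock, Madrid, Oliveira e Silva, Stovall and Tautges \cite{BCF}, who used it for a sharp Fourier extension inequality over finite fields and trace it to Beckner \cite{Beckner}. They merge two letters of an alphabet, factor their functional exactly, and condition on the merged object. What remains is largest when the two letters carry equal mass. We merge two spins instead. The functional then factors into two even log-concave functions of two Gaussian vectors, and equal variances make these vectors independent. Royen's Gaussian correlation inequality \cite{Royen} supplies the two-point estimate.

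Non-convex mean-field models have seen rapid progress. Mourrat \cite{Mourrat} proved an asymptotic upper bound for the bipartite free energy, and Issa \cite{Issa} and Bates--Sohn \cite{BS} proved lower bounds for balanced models. Chen, Issa and Mourrat \cite{CIM} then identified the limit for all multi-species models with centered Ising spins, and Boursier and Mourrat \cite{BM} treated external fields. For the Hopfield model, the limit is the subject of \cite{CCM,BD,Ali}. The closest antecedent of our two-point step is a convexity property of a one-spin cascade functional, on which \cite{CIM} relies.

These works concern a large number of spins divided into a fixed number of species. The existence of the limiting free energy in the multi-species and Hopfield models, which also follows from Corollary~\ref{super}, is therefore not new. To our knowledge, the inequalities at finite size, their distributional form, the equality case, and the bound for arbitrary graphs are new.

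\subsection{Outline of the proof}

\begin{itemize}[leftmargin=1.6em]
\item \textbf{Section 2.} We show that averaging over a partition can be achieved by averaging two indices at a time.
\item \textbf{Section 3.} We express ground states and free energies through $\Lambda_\Psi$. This reduces the inequalities of Theorem~\ref{main} and both corollaries to Theorem~\ref{general}.
\item \textbf{Section 4.} We recall the Gaussian correlation inequality and derive a strict version of it.
\item \textbf{Section 5.} We prove the two-point inequality, which yields Theorem~\ref{general} and the equality case of Theorem~\ref{main}.
\item \textbf{Section 6.} We apply the same factorization to non-Gaussian disorder, and find that the uniform distribution on variables maximizes the probability that a random $k$-SAT formula is satisfiable.
\end{itemize}

\section{Notation: permutations, pinches, and disjoint unions}

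A permutation $\pi$ of $[n]$ acts on $m$-profiles by $(\pi C)_I:=C_{\pi^{-1}(I)}$. This action is orthogonal for the norm $\|C\|^2:=\sum_I\operatorname{tr}(C_I^2)$. Profiles are $1$-profiles, and $\bar v=v^\Pi$ when $\Pi$ has a single block.

For distinct $a,b\in[n]$, let $(a\,b)$ be the transposition. Following the terminology of \cite{BCF}, we call
\[
C^{ab}:=\tfrac12\big(C+(a\,b)C\big)
\]
the \emph{pinch} of $C$ at $a$ and $b$. For each $J\subset[n]\setminus\{a,b\}$, it replaces $C_{J\cup\{a\}}$ and $C_{J\cup\{b\}}$ by their mean. It leaves $C_J$ and $C_{J\cup\{a,b\}}$ unchanged.

If $v$ and $v'$ are profiles on disjoint sets of spins, their \emph{disjoint union} $v\oplus v'$ agrees with $v$ and $v'$ on the nonempty subsets of these sets, equals $v_\emptyset+v'_\emptyset$ at $\emptyset$, and vanishes elsewhere. Its Hamiltonian has the law of the sum of independent copies of $H_v$ and $H_{v'}$. Hence
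\begin{equation}\label{union}
F_{v\oplus v'}=F_v+F_{v'},\qquad M_{v\oplus v'}\overset{d}{=}M_v+M_{v'}\quad\text{(independent summands)}.
\end{equation}

\begin{lemma}\label{averaging}
Let $\Phi$ be a continuous function on $m$-profiles. Suppose that $\Phi(C^{ab})\le\Phi(C)$ for all $C$ whenever $a$ and $b$ lie in the same block of $\Pi$. Then $\Phi(C^\Pi)\le\Phi(C)$ for all $C$.
\end{lemma}

\begin{proof}
Fix $C$ and consider the nonempty compact set of $m$-profiles
\[
\mathcal K:=\{C':\ (C')^\Pi=C^\Pi,\ \|C'\|\le\|C\|,\ \Phi(C')\le\Phi(C)\}.
\]
A pinch within a block is an orthogonal projection that preserves positive semidefiniteness and the average over $\Pi$. It therefore maps $\mathcal K$ into itself, and it strictly decreases the norm of any element that it does not fix.

An element of $\mathcal K$ of least norm is thus fixed by every transposition within a block. These transpositions generate the group preserving the blocks, so this element equals its own average, which is $C^\Pi$.
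\end{proof}

\section{Reduction to a Laplace functional}

In this section we assume Theorem~\ref{general}.

\subsection{Ground states and free energies}

\begin{proposition}\label{reduction}
Let $h:\R^m\to\R$ be convex and of at most polynomial growth. Then
\begin{enumerate}[label=(\roman*)]
\item $\displaystyle\max_\sigma h(X_C(\sigma))\preceq\max_\sigma h(X_{C^\Pi}(\sigma))$;
\item $\displaystyle\E\log\sum_\sigma e^{h(X_C(\sigma))}\le\E\log\sum_\sigma e^{h(X_{C^\Pi}(\sigma))}$.
\end{enumerate}
\end{proposition}

\begin{proof}
For (i), fix $t\in\R$ and take the convex function $\Psi=j\,(h-t)_+$. By dominated convergence,
\[
\lim_{j\to\infty}\Lambda_{j(h-t)_+}(C)=\Prob\Big(\max_\sigma h(X_C(\sigma))\le t\Big).
\]
The same holds for $C^\Pi$, and Theorem~\ref{general} gives (i).

For (ii), recall that $\log z=\int_0^\infty(e^{-s}-e^{-sz})\,ds/s$ for $z>0$, with an integrand of constant sign. The variable $\log\sum_\sigma e^{h(X_C(\sigma))}$ is integrable, so Fubini's theorem yields
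\begin{equation}\label{frullani}
\E\log\sum_\sigma e^{h(X_C(\sigma))}=\int_0^\infty\big(e^{-s}-\Lambda_{se^h}(C)\big)\frac{ds}s .
\end{equation}
Each function $se^h$ is convex and nonnegative, so Theorem~\ref{general} applies under the integral.
\end{proof}

Taking $m=1$, a single block, and $h(x)=x$ or $h(x)=\beta x$ gives the two inequalities of Theorem~\ref{main}. Its equality case is proved in Section~\ref{sec:pinch}.

\subsection{The corollaries}

\begin{proof}[Proof of Corollary~\ref{graphs}]
Let $v$ be the profile of $L$ disjoint copies of $G$, and put $N:=Ln$. This graph has $ND/2$ edges, so $\bar v$ equals $D/(N-1)$ on pairs and vanishes elsewhere. Thus $H_{\bar v}$ is the SK Hamiltonian on $N$ spins multiplied by $\gamma_N:=\sqrt{DN/(N-1)}$. By \eqref{union} and Theorem~\ref{main},
\[
\frac1nF_G(\beta)\le\frac1NF_N^{\SK}(\beta\gamma_N),\qquad\frac1n\E M_G\le\frac{\gamma_N}N\,\E M_N^{\SK}.
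\]
The derivative of $F_N^{\SK}/N$ lies between $0$ and $\E M_N^{\SK}/N\le\sqrt{\log2}$. We may therefore let $L\to\infty$, and we obtain both bounds with weak inequalities.

For strictness, note that the profile of two disjoint copies of $G$ differs from its average. The equality case of Theorem~\ref{main}, followed by the weak bound for the complete graph $K_{2n}$, gives
\[
\frac1nF_G(\beta)<\frac1{2n}F_{K_{2n}}\Big(\beta\sqrt{\tfrac D{2n-1}}\Big)\le\Par(\beta\sqrt D).
\]
The statement about $\mathbb Z^d$ follows by taking tori, for which $D=2d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{super}]
Let $v$ and $v'$ be the profiles of the models $(\bn,c)$ and $(\bn',c')$. Let $\Pi$ have blocks $B_s\cup B_s'$ for $1\le s\le r$. The total variance of type $\bp$ in $v\oplus v'$ is $c_\bp+c'_\bp$. Permutations preserving the blocks act transitively on the sets of each type, so $(v\oplus v')^\Pi$ is the profile of $(\bn+\bn',c+c')$. The claim follows from \eqref{union} and Proposition~\ref{reduction}.

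For the pattern models $(N,P)$ and $(N',P')$, take $n=N+N'$, $m=P+P'$ and $h(y)=\sum_{\mu\le m}\phi(y_\mu)$. Let $C$ vanish off singletons, with
\[
C_{\{i\}}=\frac1N\begin{pmatrix}\mathrm{Id}_P&0\\0&0\end{pmatrix}\quad(i\le N),\qquad
C_{\{i\}}=\frac1{N'}\begin{pmatrix}0&0\\0&\mathrm{Id}_{P'}\end{pmatrix}\quad(i>N).
\]
Then $h(X_C)$ is the sum of two independent pattern Hamiltonians on disjoint sets of spins. Averaging over all permutations gives the matrix $\mathrm{Id}_m/(N+N')$ at every singleton, which is the model $(N+N',P+P')$. Apply Proposition~\ref{reduction} to $h$ and to $\beta h$.
\end{proof}

\begin{remark}
Let $x=(\bn,c)$ with $c\ne0$, and let $t\in\R$. By Corollary~\ref{super}, the sequences $F_{Nx}(\beta)$ and $\log\Prob(M_{Nx}>Nt)$ are superadditive in $N$. Fekete's lemma gives
\[
\lim_{N\to\infty}\frac{F_{Nx}(\beta)}N=\sup_N\frac{F_{Nx}(\beta)}N,\qquad
\lim_{N\to\infty}\frac{\log\Prob(M_{Nx}>Nt)}N=\sup_N\frac{\log\Prob(M_{Nx}>Nt)}N .
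\]
So the upper tail of the ground state has an exponential rate in every such model, convex or not.
\end{remark}

\begin{example}
Consider the bipartite model with $N$ spins on each side, and let $R_1,R_2$ be the normalized overlaps of the two sides. Its covariance satisfies $NR_1R_2\le\frac N2(R_1^2+R_2^2)$, with equality on the diagonal. The right side is the covariance of two independent SK Hamiltonians plus an independent standard Gaussian $g$. Slepian's lemma and Gaussian interpolation, used as in \cite{Issa,BS}, give the left inequalities below. Theorem~\ref{main} and Corollary~\ref{graphs} give the right ones:
\[
M_N^{\SK}+\widetilde M_N^{\SK}+g\ \preceq\ M_N^{\bip}\ \preceq\ \sqrt{\tfrac{2N}{2N-1}}\,M_{2N}^{\SK},
\qquad
\frac{F_N^{\SK}(\beta)}N\le\frac{F_N^{\bip}(\beta)}{2N}<\Par(\beta).
\]
This recovers the fact that the two models have the same limiting free energy \cite{CIM}. It also shows that the finite-size error of the bipartite model is at most that of the SK model, for which see \cite{AL}.
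\end{example}

\section{A correlation inequality}

Royen's theorem \cite{Royen} (see also \cite{LM}) states that
\[
\gamma(K\cap L)\ge\gamma(K)\,\gamma(L)
\]
for every centered Gaussian measure $\gamma$ on a Euclidean space and all closed convex sets $K,L$ symmetric about the origin. We use it in the following form. Call a function \emph{admissible} if it is positive, continuous, even and log-concave. Such a function attains its maximum at the origin.

\begin{lemma}\label{gci}
Let $(U,V)$ be a centered Gaussian vector in $\R^l\times\R^l$, possibly degenerate, and let $f_+,f_-$ be admissible functions on $\R^l$. Then
\begin{equation}\label{gcieq}
\E\big[f_+(U)f_-(V)\big]\ge\E f_+(U)\;\E f_-(V).
\end{equation}
The inequality is strict if the following three conditions hold: $\Gamma:=\E[UV^{\mathsf T}]\ne0$; $f_-$ tends to $0$ at infinity; and $f_+(u)e^{\varepsilon|u|^2/2}$ is log-concave for some $\varepsilon>0$.
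\end{lemma}

\begin{proof}
The nonempty superlevel sets of $f_\pm$ are closed, convex and symmetric. Apply Royen's theorem to the sets $\{(u,w):f_+(u)\ge s\}$ and $\{(u,w):f_-(w)\ge t\}$, and integrate over $s,t>0$. This gives \eqref{gcieq}.

Now assume the three conditions, and put $\tilde f(u):=f_+(u)e^{\varepsilon|u|^2/2}$, an admissible function. Let $\E_\varepsilon$ denote expectation under the measure with density $e^{-\varepsilon|U|^2/2}/z$, where $z:=\E e^{-\varepsilon|U|^2/2}$. Under this measure $(U,V)$ is again a centered Gaussian vector, and
\[
\Cov_\varepsilon(V)=\Cov(V)-Q,\qquad Q:=\Gamma^{\mathsf T}\big(\varepsilon^{-1}\mathrm{Id}+\Cov(U)\big)^{-1}\Gamma .
\]
The matrix $Q$ is positive semidefinite and nonzero. Applying \eqref{gcieq} under $\E_\varepsilon$, we get
\[
\E\big[f_+(U)f_-(V)\big]=z\,\E_\varepsilon\big[\tilde f(U)f_-(V)\big]\ge z\,\E_\varepsilon\tilde f(U)\;\E_\varepsilon f_-(V)=\E f_+(U)\;\E_\varepsilon f_-(V).
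\]

It remains to show that $\E_\varepsilon f_-(V)>\E f_-(V)$. Set $\kappa(w):=\E_\varepsilon f_-(V+w)$. Then $\E f_-(V)=\E\kappa(W)$ with $W\sim N(0,Q)$. Anderson's inequality \cite{Anderson} says that shifting a centered Gaussian vector cannot increase the probability of a symmetric convex set, so $\kappa\le\kappa(0)$. Moreover, $\kappa$ tends to $0$ at infinity, $\kappa(0)>0$, and $W$ is unbounded. Hence $\E\kappa(W)<\kappa(0)$, as required.
\end{proof}

\begin{example}
Take $n=2$ and a profile supported on singletons. Put
\[
U=\sqrt{v_1}g_1+\sqrt{v_2}g_2,\qquad V=\sqrt{v_1}g_1-\sqrt{v_2}g_2 .
\]
Then $M_v=\max(|U|,|V|)$. Both variables have variance $v_1+v_2$, and their covariance is $v_1-v_2$. The relation $M_v\preceq M_{\bar v}$ thus reads
\[
\Prob(|U|\le t,\ |V|\le t)\ge\Prob(|U|\le t)\,\Prob(|V|\le t),
\]
which is \v Sid\'ak's inequality \cite{Sidak}. The next section shows that the general case has the same shape.
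\end{example}

\section{An extremal property of the uniform profile}\label{sec:pinch}

\begin{proposition}\label{pinch}
Let $C$ be an $m$-profile, let $a\ne b$, and let $\Psi:\R^m\to[0,\infty)$ be convex. Then
\[
\Lambda_\Psi(C^{ab})\le\Lambda_\Psi(C).
\]
The inequality is strict if $m=1$, $\Psi(x)=se^{\beta x}$ with $s,\beta>0$, and $C^{ab}\ne C$.
\end{proposition}

We first deduce the two theorems from it.

\begin{proof}[\textbf{Proof of Theorems~\ref{general} and \ref{main}}]
Write $X_I=C_I^{1/2}G_I$ with standard Gaussian vectors $G_I$. Dominated convergence shows that $\Lambda_\Psi$ is continuous in $C$. Theorem~\ref{general} now follows from Proposition~\ref{pinch} and Lemma~\ref{averaging}, and the inequalities of Theorem~\ref{main} follow from Proposition~\ref{reduction}.

If $v\ne\bar v$, some transposition $(a\,b)$ moves $v$. The strict part of Proposition~\ref{pinch} and \eqref{frullani} give $F_v(\beta)<F_{v^{ab}}(\beta)$. The profile $v^{ab}$ has the same average as $v$, so $F_{v^{ab}}(\beta)\le F_{\bar v}(\beta)$. This settles the equality case.
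\end{proof}

From now on $a$ and $b$ are fixed. The letter $J$ ranges over subsets of $[n]\setminus\{a,b\}$, and $\tau$ ranges over configurations of the spins in $[n]\setminus\{a,b\}$.

\subsection{An exact factorization under merging two spins}

For a family $u=(u_J)$ of vectors in $\R^m$, write $u(\tau):=\sum_J\tau_Ju_J$. Define four such families by
\[
A_J:=X_J,\qquad B_J:=X_{J\cup\{a,b\}},\qquad
U_J:=X_{J\cup\{a\}}+X_{J\cup\{b\}},\qquad V_J:=X_{J\cup\{a\}}-X_{J\cup\{b\}}.
\]
There are two ways to merge $a$ and $b$ into one spin: they may be parallel or antiparallel. If $\tau$ is the restriction of $\sigma$ to the other spins, then
\begin{equation}\label{split}
X_C(\sigma)=\begin{cases}A(\tau)+B(\tau)+\sigma_aU(\tau)&\text{if }\sigma_b=\sigma_a,\\
A(\tau)-B(\tau)+\sigma_aV(\tau)&\text{if }\sigma_b=-\sigma_a.\end{cases}
\end{equation}

\begin{lemma}\label{factor}
For fixed $A$ and $B$, the functions
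\[
f_\pm(u):=\exp\Big(-\sum_\tau\Big[\Psi\big(A(\tau)\pm B(\tau)+u(\tau)\big)+\Psi\big(A(\tau)\pm B(\tau)-u(\tau)\big)\Big]\Big)
\]
are admissible, and
\[
\exp\Big(-\sum_{\sigma\in\Sigma_n}\Psi\big(X_C(\sigma)\big)\Big)=f_+(U)\,f_-(V).
\]
\end{lemma}

\begin{proof}
The identity is \eqref{split}, summed over $\tau$ and over the four values of $(\sigma_a,\sigma_b)$. Each bracket in the definition of $f_\pm$ is a finite convex function of $u$, because $u\mapsto u(\tau)$ is linear. It is even because $u\mapsto-u$ exchanges its two terms.
\end{proof}

No symmetry of $\Psi$ is needed here. Evenness comes from the sum over the merged spin.

\subsection{The effect of a pinch}

\begin{lemma}\label{law}
The pair $(A,B)$ is independent of $(U,V)$. The laws of $(A,B)$, of $U$ and of $V$ are the same for $C$ and for $C^{ab}$. For $C^{ab}$, the vectors $U$ and $V$ are independent.
\end{lemma}

\begin{proof}
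The pair $(A,B)$ involves only the $X_I$ with $|I\cap\{a,b\}|\in\{0,2\}$, whose covariances the pinch leaves alone. The pair $(U,V)$ involves only the remaining $X_I$. The pairs $(U_J,V_J)$ are independent for different $J$, and
\begin{equation}\label{cov}
\Cov(U_J)=\Cov(V_J)=C_{J\cup\{a\}}+C_{J\cup\{b\}},\qquad
\E[U_JV_J^{\mathsf T}]=C_{J\cup\{a\}}-C_{J\cup\{b\}} .
\end{equation}
The pinch preserves the sum in \eqref{cov} and makes the difference zero. Uncorrelated jointly Gaussian vectors are independent.
\end{proof}

\subsection{Proof of Proposition~\ref{pinch}}

\begin{proof}
Condition on $(A,B)$. By Lemmas~\ref{factor} and \ref{law},
\begin{equation}\label{difference}
\Lambda_\Psi(C)-\Lambda_\Psi(C^{ab})
=\E_{A,B}\Big[\E_{U,V}\big[f_+(U)f_-(V)\big]-\E_Uf_+(U)\;\E_Vf_-(V)\Big],
\end{equation}
where $(U,V)$ has the law determined by $C$. By Lemma~\ref{gci}, the expression inside the outer expectation is nonnegative for every $(A,B)$.

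Now let $m=1$, $\Psi(x)=se^{\beta x}$ and $C^{ab}\ne C$. We check the three conditions for strictness in Lemma~\ref{gci}. First, \eqref{cov} shows that $\E[UV^{\mathsf T}]\ne0$. Next,
\[
-\log f_\pm(u)=\sum_\tau w_\pm(\tau)\cosh\big(\beta u(\tau)\big),\qquad w_\pm(\tau):=2s\,e^{\beta(A(\tau)\pm B(\tau))}>0 .
\]
Parseval's identity gives $\sum_\tau u(\tau)^2=2^{n-2}|u|^2$, so $f_-$ tends to $0$ at infinity. Finally, $\cosh x-x^2/2$ is convex. Hence $f_+(u)e^{\varepsilon|u|^2/2}$ is log-concave for $\varepsilon:=2^{n-2}\beta^2\min_\tau w_+(\tau)$.

The expression inside the outer expectation in \eqref{difference} is therefore positive for every $(A,B)$, and the inequality is strict.
\end{proof}

\begin{remark}
Both hypotheses on the disorder matter.

Replace the $g_I$ by random signs, and take three spins with pair couplings of total variance $3$. The uniform triangle has expected ground state $2$. Two edges of variance $3/2$ give $\sqrt6>2$.

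Centered Gaussian external fields are covered by Theorem~\ref{main}, as the terms with $|I|=1$. A deterministic field $h$ is not. For two noninteracting spins at $\beta=1$, the free energy becomes $\psi(v_1)+\psi(v_2)$, where $\psi(v):=\E\log2\cosh(h+\sqrt v\,g)$. We have
\[
\psi''(0)=\tfrac12(1-\tanh^2h)(3\tanh^2h-1),
\]
which is positive for large $h$. For small total variance, the uniform profile is then not a maximizer.
\end{remark}

\section{A discrete counterpart}

For random formulas the same factorization applies, and Parseval's identity takes the place of Royen's theorem. Let $\theta$ be a probability distribution on $[n]$. Form a conjunction of $\ell$ clauses with $k$ literals each. All literals are independent; each has a uniform sign and, independently, a variable with law $\theta$. Let $S(\theta)$ be the probability that the formula is satisfiable.

Non-uniform models of this kind are studied in \cite{FKRSS,FR}. Those papers exclude repeated variables within a clause. We allow them, and make no claim about that variant.

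\begin{theorem}\label{sat}
Let $n,\ell\ge2$ and $k\ge1$. Replacing two unequal weights of $\theta$ by their mean strictly increases $S(\theta)$. Consequently, the uniform distribution is the unique maximizer of $S$.
\end{theorem}

\begin{proof}
Index the literals by $e\in E:=[\ell]\times[k]$, with variables $T_e$ and signs $\epsilon_e$. The literal $e$ is true under $\sigma$ when $\epsilon_e\sigma_{T_e}=1$. For $y\in\{-1,1\}^E$, put $\varphi(y)=1$ if all $k$ coordinates of some clause equal $-1$, and $\varphi(y)=0$ otherwise. Then
\begin{equation}\label{unsat}
1-S(\theta)=\E\prod_{\sigma\in\Sigma_n}\varphi\big((\epsilon_e\sigma_{T_e})_{e\in E}\big).
\end{equation}

Suppose that $\theta_a\ne\theta_b$. Set $\rho:=\theta_a/(\theta_a+\theta_b)$ and $E_*:=\{e:T_e\in\{a,b\}\}$. Condition on $E_*$ and on $(T_e,\epsilon_e)_{e\notin E_*}$. The law of these data does not change when $\theta_a$ and $\theta_b$ are averaged.

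For $e\in E_*$, let $\eta_e=1$ if $T_e=a$ and $\eta_e=-1$ if $T_e=b$. Conditionally, the $\eta_e$ are independent with mean $2\rho-1$, and they are independent of the uniform vector $\epsilon_*:=(\epsilon_e)_{e\in E_*}$. For $y\in\{-1,1\}^{E_*}$, define the even function
\[
f(y):=\prod_\tau\varphi(y,z_\tau)\,\varphi(-y,z_\tau),\qquad z_\tau:=(\epsilon_e\tau_{T_e})_{e\notin E_*},
\]
where $\tau$ ranges over assignments of the variables other than $a$ and $b$.

In \eqref{unsat}, the assignments with $\sigma_a=\sigma_b$ contribute $f(\epsilon_*)$. The others contribute $f(\eta\epsilon_*)$, with the product taken coordinatewise. Expand $f(y)=\sum_R\hat f(R)y_R$; only sets $R$ of even size occur. The conditional expectation of the product in \eqref{unsat} is then
\[
\E\big[f(\epsilon_*)f(\eta\epsilon_*)\big]=\sum_{\substack{R\subset E_*\\|R|\text{ even}}}\hat f(R)^2\,(2\rho-1)^{|R|}.
\]
This is smallest at $\rho=\frac12$, and only there unless $f$ is constant.

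The event $E_*=E$ has positive probability. On it, $f(y)=\varphi(y)\varphi(-y)$, which is not constant because $\ell\ge2$. This proves the first assertion. The second follows because the polynomial $S$ attains its maximum on the simplex.
\end{proof}

\end{document}
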